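# Uniqueness does not imply convergence in mean field games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a mean field game on the two-dimensional torus with Hamiltonian $|p|^2/2$, independent Brownian noises, no running coupling and a smooth terminal payoff. For every horizon but one, and every initial measure, the mean field game system has a unique solution, which is linearly stable and Lipschitz in the data. The $N$-player Nash system has a unique smooth solution for every $N$. Nevertheless, for every sufficiently long horizon and every initial measure, the Nash equilibria do not converge to the mean field solution. Every subsequential limit is random and differs from that solution almost surely. The proof rests on a dimension-free estimate for Nash systems that requires no monotonicity, smallness or separability.

## 1. Introduction

### The problem

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and let $\mathcal P$ be the set of probability measures on it, with the 1-Wasserstein distance $\mathbf d$. For $\mathbf z\in(\mathbb T^d)^N$ put $\mu_{\mathbf z}=\frac1N\sum_i\delta_{z_i}$.

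On a time interval $[t_0,\tau]$, player $i$ controls $dX^i_t=\alpha^i(t,\mathbf X_t)\,dt+dW^i_t$ and maximizes
$$\mathbb E\Big[G^{N,i}(\mathbf X_\tau)-\tfrac12\int_{t_0}^\tau|\alpha^i|^2dt\Big].$$
The payoffs $G^{N,i}$ are smooth and satisfy, for some fixed $K$,
$$|G^{N,i}(\mathbf z)-G(z_i,\mu_{\mathbf z})|\le K/N. \tag{1}$$
This covers both usual conventions, in which the empirical measure does or does not count player $i$. We always take $N\ge K$.

The closed-loop equilibrium is $\alpha^i=D_iv^i$, where $v^i=v^{N,i}$ solves the Nash system
$$\partial_tv^i+\tfrac12\sum_j\Delta_jv^i+\tfrac12|D_iv^i|^2+\sum_{j\ne i}D_jv^j\cdot D_jv^i=0,\qquad v^i(\tau)=G^{N,i}. \tag{2}$$
This system has a unique smooth solution. Existence follows from the theory of Bensoussan–Frehse [3] and Xing–Žitković [19]. It gives global smooth solutions, for smooth periodic data, of systems
$$\partial_tv^i+\tfrac12\Delta v^i+\ell(Dv)\cdot Dv^i+q^i(Dv)=0$$
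with smooth $\ell,q^i$ satisfying $|\ell|\le C|Dv|$ and $|q^i|\le C|Dv^i|^2$. Uniqueness holds because the difference of two smooth solutions solves a linear parabolic system.

We write $\mathbb P_{t,\mathbf z}$ for the law of the equilibrium started from $\mathbf z$ at time $t$, and $\mu_s=\mu^N_s=\mu_{\mathbf X_s}$.

The formal limit as $N\to\infty$ is the mean field game system
$$\begin{cases}\partial_tu+\frac12\Delta u+\frac12|\nabla u|^2=0,& u(\tau)=G(\cdot,m(\tau)),\\ \partial_tm-\frac12\Delta m+\operatorname{div}(m\nabla u)=0,& m(t_0)=m_0.\end{cases} \tag{3}$$
Here $u$ is classical and $m\in C([t_0,\tau];\mathcal P)$ is a distributional solution. The *convergence problem* asks when (3) is really the limit of (2).

### Previous results

Cardaliaguet, Delarue, Lasry and Lions [5] proved convergence under Lasry–Lions monotonicity, using a smooth solution of the master equation. Later work weakened the regularity or changed the type of monotonicity [9, 18].

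Ambrose, Lopes Filho, Mazzucato and Nussenzveig Lopes [2] seek to go beyond such structural hypotheses. Under a smallness condition they prove existence, uniqueness and continuous dependence for measure data, for a class of nonlocal Hamiltonians that includes the quadratic one. They present this as the first step towards the $N$-player limit. This raises the question of whether well-posedness of (3) for all measure data is itself enough for convergence.

The strongest general result is due to Lacker [16]; see also [15, 17]. For compact action sets, limit points of closed-loop equilibria are *weak* equilibria, which may be random. Convergence follows if the weak equilibrium is unique. Lacker also found weak equilibria that are not mixtures of classical ones, in games with several classical equilibria.

Which equilibria are limits of *exact* Nash equilibria is largely open [4, 8, 10]. The answer is known for a two-state closed-loop model [7], for open-loop linear-quadratic models [8, 11], and for open-loop submodular potential games with generic initial data [10]. In all these cases the limit is concentrated on classical equilibria. Known failures of convergence rely on punishment strategies in infinite-horizon games with many $N$-player equilibria [6, 12], or concern models without noise [13].

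### New results

We show that well-posedness is not enough, even in the standard model above.

**Theorem 1.** *Let $d=2$. There exist $\tau>0$ and a smooth payoff $G:\mathbb T^2\times\mathcal P\to\mathbb R$ with the following properties.*

**(a)** *For every $t_0<\tau$ with $t_0\neq0$, and every $m_0\in\mathcal P$, system (3) has exactly one solution $(u,m)$. It is linearly stable: the linearized system with zero initial datum has only the zero solution. For each $k$, the map $m_0\mapsto(u,m)$ is Lipschitz from $\mathcal P$ to $C([t_0,\tau];C^k\times\mathcal P)$.*

*Moreover, for every $t_0<0$ there is an open set $\mathcal O\subset\mathcal P$ containing the uniform measure, with $\mathcal O=\mathcal P$ when $|t_0|$ is large, such that the following hold for all $m_0\in\mathcal O$.*

**(b)** *The Nash equilibria avoid the mean field solution, wherever the players start:*
$$\lim_{\delta\downarrow0}\ \limsup_{N\to\infty}\ \sup_{\mathbf z}\ \mathbb P_{t_0,\mathbf z}\big(\mathbf d(\mu^N_\tau,m(\tau))\le\delta\big)=0 .$$

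**(c)** *Suppose the players start from $\mathbf z^N$ with $\mu_{\mathbf z^N}\to m_0$. Then no subsequence of $\mu_\tau^N$ has a deterministic limit in law.*

**(d)** *If in addition $m_0$ has full support, the values do not converge either:*
$$\liminf_{N\to\infty}\frac1N\sum_{i}\big|v^{N,i}(t_0,\mathbf z^N)-u(t_0,z^N_i)\big|>0 .$$

Here "smooth" means that $G(z,m)$ is a real-analytic function of $(z,g(m))$, where the scalar function $g$ is $C^\infty$ on a neighbourhood of $\mathcal P$ in $H^{-k}$ for every $k\ge2$.

To my knowledge, this is the first smooth, nondegenerate example in which the Nash system and the mean field game system are both uniquely solvable and the second is not the limit of the first.

The main obstacle is the lack of derivative bounds for (2), uniform in $N$, in the absence of monotonicity. We replace them by a general estimate. Consider the Nash system for a possibly nonseparable Hamiltonian,
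$$\partial_tv^i+\tfrac12\sum_j\Delta_jv^i+H(z_i,D_iv^i,\mu_{\mathbf z})+\sum_{j\ne i}\alpha^j\cdot D_jv^i=0,\qquad \alpha^j=D_pH(z_j,D_jv^j,\mu_{\mathbf z}), \tag{4}$$
with terminal data satisfying (1). We assume:

- $H$ and $G$ are smooth after the substitution $m=\mu_{\mathbf z}$;
- $|D_p^2H|\le L$ and $|\nabla_zH|\le L(1+|p|)$, with $L\ge1$;
- $H$, $G$ and each of their $(z,p)$-derivatives are bounded for bounded $p$, uniformly in $m$.

Let $\mathcal L=\sum_j(\frac12\Delta_j+\alpha^j\cdot D_j)$ be the equilibrium generator. Define $U(t,z,\mathbf z)$ by
$$(\partial_t+\mathcal L+\tfrac12\Delta)U+H(z,\nabla U,\mu_{\mathbf z})=0,\qquad U(\tau)=G(z,\mu_{\mathbf z}). \tag{5}$$
Throughout, $\nabla$, $\Delta$, $\operatorname{div}$ and function norms refer to the single variable $z$. One can think of $U$ as the value of an extra player who observes the game but does not affect it. Put
$$e^i=v^i-U(t,z_i,\mathbf z),\qquad \theta^i=D_iv^i-\nabla U(t,z_i,\mathbf z),\qquad |\theta|^2=\sum_i|\theta^i|^2 .$$
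For a function $F(t,\mathbf z)$ we write $F_s=F(s,\mathbf X_s)$.

**Theorem 2.** *Fix an integer $k>d/2+1$. Every smooth solution of (4) satisfies*
$$\sum_i|e^i(t,\mathbf z)|^2+\mathbb E_{t,\mathbf z}\int_t^\tau|\theta_s|^2ds\ \le\ C\,\mathbb E_{t,\mathbf z}\int_t^\tau\sum_i\|D_iU_s\|_{H^k}^2\,ds+\frac{CK^2}N,$$
*and the expectation on the right is at most $C$. The constant depends only on $d$, $k$, the bounds listed above and an upper bound for $\tau-t$. It does not depend on $N$ or on the regularity of the data in $m$.*

Thus each player's control is, on average, within $N^{-1/2}$ of that of a player with no influence. This quantifies Lacker's principle that few players can be influential at once [16], which has a static antecedent in [1].

### The mechanism

The payoff depends on the population through one number $a=g(m(\tau))$. In the mean field game, $a$ is determined by a constraint $R(t,m(t),a)=0$, with $\partial_aR$ of order $-t^2$ near $t=0$.

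In the $N$-player game, the players' forecast $A_t$ of $a$ is a martingale. It must absorb the sampling noise in this constraint, so that roughly $t^2\,dA\approx N^{-1/2}dB$. At times $t\sim N^{-1/3}$ this produces fluctuations of order one. The population thus generates a common noise of its own, which system (3) cannot describe.

## 2. Proof of Theorem 2

Let $P_s=e^{s\Delta/2}$.

**Step 1: bounds on $U$.** The coefficients of $\mathcal L$ do not depend on $z$. Differentiating (5) in $z$ and applying the maximum principle therefore bounds $\nabla U$, and then $U$, independently of $N$. In particular, the scalar uniformly parabolic equation (5) has a global smooth solution. Duhamel's formula reads
$$U(t,\cdot,\mathbf z)=\mathbb E_{t,\mathbf z}\Big[P_{\tau-t}G(\cdot,\mu_\tau)+\int_t^\tau P_{s-t}H(\cdot,\nabla U_s,\mu_s)\,ds\Big].$$
We have $\|P_sF\|_{C^n}\le Cs^{-1/2}\|F\|_{C^{n-1}}$. Also, for $n\ge2$, a bound on $\|U\|_{C^{n-1}}$ gives $\|H(\cdot,\nabla U,m)\|_{C^{n-1}}\le C(1+\|U\|_{C^n})$. Induction and the singular Gronwall lemma yield
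$$\|U(t,\cdot,\mathbf z)\|_{C^n}\le C_n\qquad\text{for all }n. \tag{6}$$

By Itô's formula,
$$\sum_i\int_t^\tau D_iU_s\cdot dW^i_s=U_\tau-U_t+\int_t^\tau\big(\tfrac12\Delta U_s+H(\cdot,\nabla U_s,\mu_s)\big)ds. \tag{7}$$
The right side is bounded in $H^k$. The Itô isometry gives $\mathbb E\int_t^\tau\sum_i\|D_iU_s\|_{H^k}^2ds\le C$.

**Step 2: comparison with $v^i$.** The maximum principle, applied to each equation of (4), bounds $v^i$. Hence $|e^i|\le C$.

Write $p^i=D_iv^i$, suppress the arguments $(z_i,\mu_{\mathbf z})$ of $H$, and evaluate derivatives of $U$ at $z=z_i$. Then
$$(\partial_t+\mathcal L)v^i=\alpha^i\cdot p^i-H(p^i),$$
$$(\partial_t+\mathcal L)\big[U(t,z_i,\mathbf z)\big]=\alpha^i\cdot\nabla U-H(\nabla U)+\operatorname{div}D_iU .$$
Since $\alpha^i=D_pH(p^i)$, Taylor's formula gives
$$|(\partial_t+\mathcal L)e^i|\le\tfrac L2|\theta^i|^2+C\|D_iU\|_{C^1}.$$
By the chain rule, $\theta^i=D_ie^i+D_iU$.

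As is usual for quadratic equations [14], we use an exponential test function, $\Phi(e)=\cosh(4Le)-1$. It satisfies $L|\Phi'|\le\Phi''/4$ and $\Phi''\ge16$. On the range of $e^i$ we also have $|\Phi'|^2\le C\Phi\le C$. Therefore
$$(\partial_t+\mathcal L)\Phi(e^i)\ \ge\ \sum_j|D_je^i|^2-C\Phi(e^i)-C\|D_iU\|_{C^1}^2 .$$
Apply Itô's formula to $\exp(Cs)\Phi(e^i_s)$ and sum over $i$. Since $\Phi(e)\ge e^2$, $\Phi(e^i_\tau)\le CK^2/N^2$ and $H^k\subset C^1$, the theorem follows. ∎

## 3. The game and its mean field solution

From now on $H=|p|^2/2$ and $z=(x,y)\in\mathbb T^2$.

### Explicit solutions

On trigonometric polynomials, $P_s$ is defined for every real $s$. For $|a|\le\frac12$ set
$$f_a=(1-\tfrac12\cos x\cos y)(1+a\cos x),\qquad \varphi=\sin^2x\,\sin^2y,$$
$$h_a=P_{-t}f_a,\qquad u_a=\log h_a,\qquad \psi_a=\frac{P_{-t}(f_a\cos y)}{h_a},\qquad \chi_a=\frac{P_{-t}(f_a\varphi)}{h_a}.$$
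Since $\frac14\le f_a\le\frac94$, there is $\tau_0\in(0,1]$ such that $\frac18\le h_a\le3$ for all $t\le\tau_0$. On this range of times, all derivatives of these functions in $(t,z,a)$ are bounded.

By the Hopf–Cole transformation, $u_a$ solves the Hamilton–Jacobi equation in (3). The product rule gives
$$(\partial_t+\tfrac12\Delta+\nabla u_a\cdot\nabla)F=0\qquad\text{for }F=\psi_a,\ \chi_a. \tag{8}$$

The example rests on the identity
$$-\partial_a\psi_a=\frac{(1-e^t)^2(1-e^t\cos2x)(1-e^t\cos2y)}{8h_a^2}. \tag{9}$$
To check it, let $\xi_n=P_{-t}\cos^nx$, $\zeta_n=P_{-t}\cos^ny$ and $\gamma=-\frac12$. Then
$$h_a^2\,\partial_a\psi_a=(\xi_1\zeta_1+\gamma\xi_2\zeta_2)(1+\gamma\xi_1\zeta_1)-(\zeta_1+\gamma\xi_1\zeta_2)(\xi_1+\gamma\xi_2\zeta_1)=\gamma(\xi_2-\xi_1^2)(\zeta_2-\zeta_1^2).$$
Finally, $\xi_2-\xi_1^2=\frac12(1-e^t)(1-e^t\cos2x)$, and likewise in $y$.

At $t=0$ we have $\psi_a=\cos y$ and $\chi_a=\varphi$, and $\partial_au_a$ does not depend on $y$. Together with (9), this gives for $|t|\le\tau_0$
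$$|\partial_x\psi_a|+|\partial_y\partial_a^2u_a|\le C|t|,\qquad |\partial_a\psi_a|+|\partial_a^2\psi_a|\le Ct^2,\qquad -\partial_a\psi_a\ge t^2\Big(\frac{\varphi}{18}-C|t|\Big). \tag{10}$$

### Choice of $\tau$

Define
$$M(t,m,a)=\int\psi_a(t)\,dm,\qquad Q(t,m,a)=\int\chi_a(t)\,dm,\qquad J(m)=\int\varphi\,dm .$$
Let $b=1/60$ and $c_0=b/36$. Let
$$\Lambda=\tfrac12\|\Delta\varphi\|_\infty+\|\nabla\varphi\|_\infty\sup_{a,\,t\le\tau_0}\|\nabla u_a(t)\|_\infty .$$
Fix $\tau\in(0,\tau_0]$ so small that $\Lambda\tau\le b/2$ and, for all $|t|\le\tau$ and all $m,a$,
$$|Q-J|\le b,\qquad |\partial_aM|\le\tfrac14, \tag{11}$$
$$J(m)\ge b\quad\Longrightarrow\quad -\partial_aM\ge c_0t^2\ \ \text{ and }\ \int|\nabla\psi_a(t)|^2dm\ge b/2 . \tag{12}$$
This is possible by (10) and because $|\nabla\psi_a(0)|^2=\sin^2y\ge\varphi$.

### The payoff

Fix a smooth $\rho:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,2b]$ and to $0$ on $[3b,\infty)$. Let $\eta\in(0,\frac14)$ be small. It will be restricted twice, in Lemmas 3 and 7.

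Let $r$ be a smooth, odd, nondecreasing function with $r=0$ on $[-\eta,\eta]$ and $r(2\eta)>\sup|\psi|$. For $t\le\tau$ and $|a|\le2\eta$ put
$$R(t,m,a)=M(t,m,a)-r(a)-a\,\rho\big(Q(t,m,a)\big)^2 .$$
The last term serves only to give uniqueness for measures with small $J$.

**Convention on constants.** Constants $C$ are independent of $\eta$, $r$, $K$ and $N$. Constants $C'$ may depend on $\eta$, $r$ and $K$, but not on $N$. Neither depends on the configuration $\mathbf z$ or on the time $t\in[0,\tau]$.

**Lemma 3.** *If $\eta$ is small, then for all $m\in\mathcal P$ and all $t\le\tau$ with $t\ne0$, we have $\partial_aR<0$. The function $R(t,m,\cdot)$ has a unique zero $a^*(t,m)$, which lies in $(-2\eta,2\eta)$.*

*Proof.* Since $|\partial_aQ|\le C\min(|t|,1)$, Young's inequality gives
$$-\partial_aR=-\partial_aM+r'+\rho^2+2a\rho\rho'\partial_aQ\ \ge\ -\partial_aM+\tfrac12\rho^2-C\eta^2\min(t^2,1).$$
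We bound $-\partial_aM+\frac12\rho^2$ from below in three cases.

- If $|t|\le\tau$ and $J\ge b$, it is at least $c_0t^2$, by (12).
- If $|t|\le\tau$ and $J<b$, then (11) gives $\rho(Q)=1$ and the lower bound $\frac14$.
- If $t\le-\tau$, it is at least $(1-e^{-\tau})^4/72$, by (9).

So $\partial_aR<0$ when $\eta$ is small. By the choice of $r$, $R(t,m,-2\eta)>0>R(t,m,2\eta)$. ∎

We now define
$$\boxed{\,g(m)=a^*(\tau,m),\qquad G(z,m)=u_{g(m)}(\tau,z).\,}$$
The function $R$ is smooth in $(m,a)\in H^{-k}\times(-2\eta,2\eta)$. By the implicit function theorem, $a^*(t,\cdot)$ is smooth near the compact convex set $\mathcal P$ for each $t\neq0$. In particular it is Lipschitz for $\mathbf d$, and $G$ is smooth in the stated sense.

### Proof of Theorem 1(a)

Let $m^a$ be the solution of the Fokker–Planck equation with drift $\nabla u_a$ and $m^a(t_0)=m_0$. By uniqueness for each equation separately, the solutions of (3) are exactly the pairs $(u_a,m^a)$ with $g(m^a(\tau))=a$. This last condition says that $R(\tau,m^a(\tau),a)=0$.

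By (8), $M$ and $Q$ are constant along $m^a$, so
$$R(\tau,m^a(\tau),a)=R(t_0,m_0,a). \tag{13}$$
Thus there is exactly one solution, given by $a=a^*(t_0,m_0)$. Lipschitz dependence follows from that of $a^*$ and a synchronous coupling of the two diffusions, whose drifts are smooth.

A solution $(\dot u,\dot m)$ of the linearized system with $\dot m(t_0)=0$ has terminal value $\dot u(\tau)=\dot a\,\partial_au_a(\tau)$, where $\dot a=Dg(m(\tau))\dot m(\tau)$. By uniqueness for the two linear equations, $(\dot u,\dot m)=\dot a\,(\partial_au_a,\partial_am^a)$. Hence $\dot a=\dot a\,\frac d{da}g(m^a(\tau))$.

Differentiate (13) and the identity $R(\tau,m^a(\tau),g(m^a(\tau)))=0$ at $a=a^*$, and subtract. This gives
$$1-\frac d{da}g(m^a(\tau))=\frac{\partial_aR(t_0,m_0,a^*)}{\partial_aR(\tau,m(\tau),a^*)}>0 .$$
So $\dot a=0$. ∎

## 4. Estimates for the $N$-player equilibrium

Write $\varepsilon=1/N$, $\mathbb E=\mathbb E_{t,\mathbf z}$ and $J_s=J(\mu_s)$. Define the players' forecast and its variance:
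$$A(t,\mathbf z)=\mathbb E\,g(\mu_\tau),\qquad q=\sum_i|D_iA|^2,\qquad V(t,\mathbf z)=\mathbb E|A_\tau-A_t|^2=\mathbb E\int_t^\tau q_s\,ds .$$
The process $A_s$ is a martingale with $dA_s=\sum_iD_iA\cdot dW^i_s$. We have $|A|\le2\eta$ and $V\le1$. Set
$$w(t,z,\mathbf z)=U(t,z,\mathbf z)-u_{A(t,\mathbf z)}(t,z).$$
Then the equilibrium control is
$$\alpha^i=\nabla u_A(t,z_i)+\nabla w(t,z_i,\mathbf z)+\theta^i. \tag{14}$$

The constants in Theorem 2 and in (6) involve only $z$-derivatives of the functions $u_a(\tau)$. They are therefore independent of $\eta$ and $r$.

**Lemma 4.** *For $0\le t\le\tau$,*
$$\|w_t\|_{C^5}\le CV,\qquad \mathbb E\int_t^\tau|\theta_s|^2ds\le CV+C'\varepsilon, \tag{15}$$
$$t\|\partial_xw_t\|_\infty+\|\partial_yw_t\|_\infty\le C\,\mathbb E\int_t^\tau s\,q_s\,ds. \tag{16}$$
*The bounds (15) also hold for $t_0\le t<0$, with constants depending on $t_0$.*

*Proof.* Since $(\partial_t+\mathcal L)A=0$, we have
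$$(\partial_t+\mathcal L+\tfrac12\Delta)w=-\beta\cdot\nabla w-\tfrac12q\,\partial_a^2u_A,\qquad w(\tau)=0,$$
where $\beta=\frac12\nabla(U+u_A)$. By (6), $\beta$ is bounded in every $C^n$. Duhamel's formula gives
$$w_t=\mathbb E\int_t^\tau P_{s-t}\big(\beta_s\cdot\nabla w_s+\tfrac12q_s\,\partial_a^2u_{A_s}(s)\big)ds. \tag{17}$$
Apply this at time $s\ge t$ and take expectations:
$$\mathbb E\|w_s\|_{C^5}\le CV(t,\mathbf z)+C\int_s^\tau(s'-s)^{-1/2}\,\mathbb E\|w_{s'}\|_{C^5}\,ds' .$$
The singular Gronwall lemma gives the first bound in (15).

Next let $Y_s=U_s-u_{A_t}(s)$, with the forecast frozen at time $t$. Then $\|Y_s\|_{C^5}\le C(V_s+|A_s-A_t|)$. Since $V_s\le1$, it follows that $\mathbb E\|Y_s\|^2_{C^5}\le CV(t,\mathbf z)$. Subtracting the equation of $u_{A_t}$ turns the right side of (7) into
$$Y_\tau-Y_t+\tfrac12\int_t^\tau\big(\Delta Y_s+\nabla(U_s+u_{A_t})\cdot\nabla Y_s\big)ds .$$
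The Itô isometry gives $\mathbb E\int_t^\tau\sum_i\|D_iU_s\|_{H^3}^2ds\le CV$. Theorem 2 now gives the second bound in (15).

For $t\ge0$, differentiate (17) in $y$ and use (10):
$$\|\partial_yw_t\|_\infty\le C\,\mathbb E\int_t^\tau(V_s+s\,q_s)\,ds .$$
Both $\mathbb E\int_t^\tau V_s\,ds=\mathbb E\int_t^\tau(s-t)q_s\,ds$ and $tV$ are at most $\mathbb E\int_t^\tau s\,q_s\,ds$. This proves (16). ∎

**Lemma 5.** *For $0\le t\le\tau$,*
$$\mathbb P_{t,\mathbf z}\Big(\sup_{t\le s\le\tau}|J_s-J_t|\ge b\Big)\le C'\varepsilon .$$

*Proof.* By Itô's formula,
$$dJ_s=\frac1N\sum_i\big(\tfrac12\Delta\varphi+\nabla U_s\cdot\nabla\varphi\big)(X^i_s)\,ds+\frac1N\sum_i\nabla\varphi(X_s^i)\cdot(\theta^i_s\,ds+dW^i_s).$$
The maximum principle gives $|\nabla U|\le\sup_a\|\nabla u_a(\tau)\|_\infty$. So the first sum changes $J$ by at most $\Lambda\tau\le b/2$.

The running supremum of the integral of the second sum has second moment at most $C'\varepsilon$. This follows from $\frac1N\sum_i|\theta^i|\le\sqrt\varepsilon\,|\theta|$, the bound (15) and Doob's inequality. Chebyshev's inequality concludes the proof. ∎

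We now follow the constraint along the game. For $t>0$ put
$$M_s=M(s,\mu_s,A_s),\qquad \lambda_s=-\partial_aM(s,\mu_s,A_s),\qquad \Sigma=\mathbb E\int_t^\tau s^2q_s\,ds .$$
By (10), $|\lambda_s|\le Cs^2$.

**Lemma 6.** *For $0<t\le s\le\tau$,*
$$dM_s=-\lambda_s\,dA_s+\sqrt\varepsilon\,dB_s+\mathcal E_s\,ds,\qquad B_s=\sqrt\varepsilon\sum_i\int_t^s\nabla\psi_A(X^i)\cdot dW^i, \tag{18}$$
*where*
$$\mathbb E\int_t^\tau|\mathcal E_s|\,ds\le C\Sigma+C'\varepsilon/t. \tag{19}$$

*Proof.* Itô's formula, (8) and (14) give (18) with
$$\mathcal E_s=\frac1N\sum_i\Big[\nabla\psi_A\cdot(\theta^i+\nabla w)+\tfrac12q\,\partial_a^2\psi_A+\nabla\partial_a\psi_A\cdot D_iA\Big](s,X^i_s).$$
By (10), (16) and the Cauchy–Schwarz inequality,
$$|\mathcal E_s|\le C\Big(\sqrt\varepsilon\,(|\theta_s|+\sqrt{q_s})+s^2q_s+\mathbb E_{s,\mathbf X_s}\int_s^\tau s'q_{s'}\,ds'\Big).$$
By Fubini's theorem, the last two terms contribute at most $C\Sigma$ to (19). For the first term, use
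$$\sqrt\varepsilon\,(|\theta|+\sqrt q)\le s^2(|\theta|^2+q)+\varepsilon s^{-2}.$$
It remains to bound the weighted integral of $|\theta|^2$. Write $s^2=t^2+\int_t^s2s'\,ds'$ and apply (15) at each time $s'$:
$$\mathbb E\int_t^\tau s^2|\theta_s|^2ds\le C\Big(t^2V+\int_t^\tau2s'\,\mathbb EV_{s'}\,ds'\Big)+C'\varepsilon=C\Sigma+C'\varepsilon .\qquad∎$$

**Lemma 7.** *If $\eta$ is small, the following holds whenever $0<t\le\tau$ and $J(\mu_{\mathbf z})\ge5b$:*
$$V\le C'\varepsilon/t^3,\qquad \mathbb E\int_t^\tau|\mathcal E_s|\,ds\le C'\varepsilon/t. \tag{20}$$
*If also $|A(t,\mathbf z)|\le\frac34\eta$, then*
$$\big|M(t,\mu_{\mathbf z},A(t,\mathbf z))\big|\le C'\varepsilon/t. \tag{21}$$

*Proof.* Apply Itô's formula to $(A_s-A_t)M_s$. Since $|d\langle A,B\rangle_s|\le C\sqrt{q_s}\,ds$ and $|A_s-A_t|\le4\eta$,
$$\mathbb E[(A_\tau-A_t)M_\tau]+\mathbb E\int_t^\tau\lambda_sq_s\,ds\ \le\ C\,\mathbb E\int_t^\tau\sqrt{\varepsilon q_s}\,ds+4\eta\,\mathbb E\int_t^\tau|\mathcal E_s|\,ds. \tag{22}$$
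By Young's inequality and (19), the right side is at most $(\frac{c_0}4+C\eta)\Sigma+C'\varepsilon/t$. This $C$ does not depend on $\eta$. We fix $\eta$ so that $C\eta\le c_0/4$ and Lemma 3 holds.

We now bound the left side of (22) from below. Let $\sigma$ be the first time at which $J_s\le4b$, or $\tau$ if there is none. By Lemma 5,
$$\mathbb E\int_\sigma^\tau q_s\,ds=\mathbb EV_\sigma\le\mathbb P(\sigma<\tau)\le C'\varepsilon .$$
Before $\sigma$, (12) gives $\lambda_s\ge c_0s^2$. Hence $\mathbb E\int_t^\tau\lambda_sq_s\,ds\ge c_0\Sigma-C'\varepsilon$.

Since $A_\tau=g(\mu_\tau)$, we have $R(\tau,\mu_\tau,A_\tau)=0$. On $\{J_\tau\ge4b\}$ the cutoff $\rho(Q)$ vanishes, by (11), so $M_\tau=r(A_\tau)$ there. Lemma 5 gives
$$\mathbb E|M_\tau-r(A_\tau)|\le C'\varepsilon. \tag{23}$$
Because $A$ is a martingale and $r$ is nondecreasing,
$$I:=\mathbb E[(A_\tau-A_t)\,r(A_\tau)]=\mathbb E\big[(A_\tau-A_t)(r(A_\tau)-r(A_t))\big]\ge0 .$$
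So (22) yields
$$I+\tfrac{c_0}2\Sigma\le C'\varepsilon/t .$$
Together with $V\le\Sigma/t^2$ and (19), this proves (20).

Suppose $|A_t|\le\frac34\eta$. Where $r(A_\tau)\neq0$, the increment $A_\tau-A_t$ has the sign of $r(A_\tau)$ and modulus at least $\eta/4$. Thus $\mathbb E|r(A_\tau)|\le4I/\eta\le C'\varepsilon/t$. Now (21) follows from $M_t=\mathbb EM_\tau-\mathbb E\int_t^\tau\mathcal E_s\,ds$, using (20) and (23). ∎

## 5. The outcome does not concentrate

Put $\omega(t)=(\varepsilon/t^3)^{1/2}$. Then, for $0<t\le\tau$,
$$t^2\omega=\sqrt{\varepsilon t},\qquad \varepsilon/t=\omega\sqrt{\varepsilon t},\qquad \varepsilon\le\omega^2. \tag{24}$$
By (20), the fluctuation of $A$ after time $t$ is at most of order $\omega(t)$. We show that it is also at least of this order.

**Lemma 8.** *There are $\kappa,\omega_0\in(0,1)$, independent of $N$, with the following property. If $0<t\le\tau/2$, $\omega(t)\le\omega_0$, $J(\mu_{\mathbf z})\ge6b$ and $|a|\le\eta/4$, then*
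$$\mathbb P_{t,\mathbf z}\big(|A_\tau-a|\ge\kappa\,\omega(t)\big)\ge\kappa .$$

*Proof.* Write $\omega=\omega(t)$. Take $\omega_0\le\eta/4$, and let $\ell\in(0,1)$ be chosen below.

Suppose first that $|A_t-a|\le\omega$. Let $\sigma$ be the first time $s\ge t$ at which
$$|A_s-A_t|=\ell\omega,\qquad\text{or}\qquad J_s=5b,\qquad\text{or}\qquad s=2t .$$
The bound (21) applies at both $(t,\mathbf z)$ and $(\sigma,\mathbf X_\sigma)$. The Itô isometry gives $\mathbb E\big|\int_t^\sigma\lambda_s\,dA_s\big|\le Ct^2\ell\omega$. Integrating (18) and using (20), we obtain
$$\sqrt\varepsilon\,\mathbb E|B_\sigma|\le C'\varepsilon/t+Ct^2\ell\omega .$$
By (24), this says that $\mathbb E|B_\sigma|\le C'(\omega+\ell)\sqrt t$.

On the other hand, (12) gives $b/2\le d\langle B\rangle_s/ds\le C$ up to time $\sigma$. In particular $\mathbb EB_\sigma^4\le Ct^2$. Hölder's inequality gives
$$\tfrac b2\,t\,\mathbb P(\sigma=2t)\le\mathbb EB_\sigma^2\le(\mathbb E|B_\sigma|)^{2/3}(\mathbb EB_\sigma^4)^{1/3}\le C'(\omega+\ell)^{2/3}\,t .$$
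Also, $\mathbb P(J_\sigma=5b)\le C'\omega^2$ by Lemma 5. Fix $\ell$ and $\omega_0$ so small that both probabilities are at most $\frac14$. Then $|A_\sigma-A_t|=\ell\omega$ with probability at least $\frac12$.

By Jensen's inequality, $|A_t-a|\le\mathbb E|A_\tau-a|$. Hence
$$2\,\mathbb E|A_\tau-a|\ge\mathbb E|A_\tau-A_t|\ge\mathbb E|A_\sigma-A_t|\ge\ell\omega/2 .$$

Now drop the assumption $|A_t-a|\le\omega$, and set $\bar\omega=\max(\omega,|A_t-a|)$. In both cases $\mathbb E|A_\tau-a|\ge\ell\bar\omega/4$. By (20), $\mathbb E|A_\tau-a|^2\le C'\bar\omega^2$. The Paley–Zygmund inequality completes the proof. ∎

Applying this lemma on many separated time scales excludes atoms.

**Proposition 9.** *For $|a|\le\eta/4$,*
$$\lim_{\delta\downarrow0}\ \limsup_{N\to\infty}\ \sup_{\mathbf z:\,J(\mu_{\mathbf z})\ge7b}\ \mathbb P_{0,\mathbf z}\big(|A_\tau-a|\le\delta\big)=0 .$$

*Proof.* Fix $n\ge2$. For $0\le k\le n$ let $\omega_k=\omega_0n^{-k}$, and define $s_k$ by $\omega(s_k)=\omega_k$. For large $N$ we have $0<s_0<\dots<s_n\le\tau/2$.

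Let $\Omega'$ be the event that $J_s\ge6b$ on $[0,\tau]$ and that
$$|A_\tau-A_{s_k}|\le\kappa\omega_{k-1}/4\qquad\text{for }1\le k\le n .$$
By Lemma 5, (20) and Chebyshev's inequality,
$$1-\mathbb P(\Omega')\le C'(\varepsilon+n\cdot n^{-2})=:\Delta_n .$$

Let $F_k=\{|A_{s_k}-a|\le\kappa\omega_{k-1}/2\}$ and $p_k=\mathbb P(F_1\cap\dots\cap F_k)$, with $p_0=1$. On $\Omega'\cap F_{k+1}$ we have $J_{s_k}\ge6b$ and $|A_\tau-a|<\kappa\omega_k$. The events $F_1,\dots,F_k$ are determined by time $s_k$. The Markov property and Lemma 8 at time $s_k$ therefore give
$$p_{k+1}\le(1-\kappa)p_k+\Delta_n .$$
So $p_n\le(1-\kappa)^n+\Delta_n/\kappa$.

If $\delta\le\kappa\omega_{n-1}/4$, then $\Omega'\cap\{|A_\tau-a|\le\delta\}\subset F_1\cap\dots\cap F_n$. For such $\delta$, the upper limit in the statement is at most $(1-\kappa)^n+C'/n$. Let $n\to\infty$. ∎

## 6. Proof of Theorem 1(b)–(d)

### The set $\mathcal O$

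Fix $t_0<0$, write $a^*=a^*(t_0,m_0)$, and define the open set
$$\mathcal O=\{m_0\in\mathcal P:\ |a^*|<\eta/4,\ \ Q(t_0,m_0,a^*)>9b\}.$$

Let $m_0$ be uniform. The function $\psi_0$ changes sign under translation by $(\pi,\pi)$. So $R(t_0,m_0,0)=0$ and $a^*=0$. Since $h_0(t_0)\le\frac32$,
$$Q(t_0,m_0,0)\ge\tfrac23\int f_0\varphi\,dm_0=\tfrac16>9b .$$
Thus $\mathcal O$ contains the uniform measure.

As $t\to-\infty$, $P_{-t}$ converges to the spatial average. Hence $\psi_a\to-a/8$ and $\chi_a\to\frac14$, uniformly in $(z,a)$. Uniformly in $m_0$, therefore, $Q\to\frac14$ and $R(t_0,m_0,\pm\eta/4)\to\mp\eta/32$ as $t_0\to-\infty$. So $\mathcal O=\mathcal P$ when $|t_0|$ is large.

### Proof of (b)

Let $m_0\in\mathcal O$. Then $g(m(\tau))=a^*$. Conservation of $Q$ and (11) give $J(m(\tau))>8b$. For small $\delta$, the event $\mathbf d(\mu_\tau,m(\tau))\le\delta$ therefore implies
$$J_\tau\ge8b\qquad\text{and}\qquad|A_\tau-a^*|\le C'\delta .$$
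Condition on the configuration at time $0$. If $J_0<7b$, the first of these events has probability at most $C'\varepsilon$, by Lemma 5. If $J_0\ge7b$, Proposition 9 applies to the second. ∎

### Proof of (c)

We prove a stronger statement: *along no subsequence does $A_\tau=g(\mu_\tau)$ converge in probability to a constant.*

Suppose that $A_\tau\to a$ in probability. Since $A$ is a bounded martingale, $\mathbb EV_s$ and $\mathbb E|A_s-a|$ tend to zero uniformly in $s\in[t_0,\tau]$. By (14) and (15),
$$\mathbb E\int_{t_0}^\tau\frac1N\sum_i|\alpha^i_s-\nabla u_a(s,X^i_s)|\,ds\to0 .$$
Itô's formula and (8) then show that, for every $s$,
$$M(s,\mu_s,a)\to M(t_0,m_0,a),\qquad Q(s,\mu_s,a)\to Q(t_0,m_0,a)$$
in probability.

Passing to the limit in $R(\tau,\mu_\tau,A_\tau)=0$ gives $R(t_0,m_0,a)=0$, so $a=a^*$. Taking $s=0$ gives $J_0\to Q(t_0,m_0,a^*)>9b$. These two facts contradict Proposition 9. ∎

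### Proof of (d)

Suppose the average in (d) tends to zero along a subsequence. By Theorem 2, $\frac1N\sum_i|e^i|\to0$. The functions $U(t_0,\cdot,\mathbf z^N)$ are uniformly bounded and uniformly Lipschitz, and $m_0$ has full support. It follows that they converge uniformly to $u_{a^*}(t_0)$. Pass to a further subsequence along which the law of $A_\tau$ converges to some $\nu$, with mean $\bar a$.

Let $\bar U(t,z,\mathbf z)=\mathbb E_{t,\mathbf z}[u_{A_\tau}(t,z)]$. It has the same terminal value as $U$. By Jensen's inequality,
$$(\partial_t+\mathcal L+\tfrac12\Delta)\bar U=-\tfrac12\mathbb E_{t,\mathbf z}|\nabla u_{A_\tau}(t,z)|^2\le-\tfrac12|\nabla\bar U|^2 .$$
The comparison principle gives $U\le\bar U$.

At time $t_0$ we can write $u_a=u_0+\log(1+a\phi)$, where $\phi=\partial_ah_a/h_0$ does not depend on $a$. In the limit we obtain, at every point of $\mathbb T^2$,
$$\log(1+a^*\phi)\le\int\log(1+a\phi)\,\nu(da)\le\log(1+\bar a\phi).$$
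The function $\partial_ah_a$ is nonzero and has zero mean, so $\phi$ takes both signs. Hence $a^*=\bar a$ and both inequalities are equalities. Strict concavity of the logarithm forces $\nu=\delta_{a^*}$. This contradicts the statement proved in (c). ∎

## 7. Remarks

**The exceptional horizon.** Suppose $t_0=0$, $\int\cos y\,dm_0=0$ and $J(m_0)\ge3b$. Then every $a\in[-\eta,\eta]$ gives a solution of (3). At all other times, the master field $u_{a^*(t,m)}(t,z)$ is single-valued and smooth. A degeneracy at one instant is thus enough to destroy convergence for all longer horizons, even though (3) is again well posed there.

A convergence proof along the lines proposed in [2] must therefore use more than well-posedness at the given horizon. Theorem 1 does not contradict convergence in the small-data regime of [2], where well-posedness is also available for all shorter horizons.

**Lipschitz Hamiltonians.** The quadratic growth of $H$ plays no role. Let $H(p)$ be smooth and convex, with bounded Hessian, and equal to $|p|^2/2$ for $|p|\le1+\sup|\nabla u_a|$. Then $u_a$ and $U$ solve the same equations as before, and $|\alpha^i-\nabla U|\le L|\theta^i|$. The proof is unchanged, with $\eta$ depending on $L$. In particular $H$ may be globally Lipschitz, as in [5].

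**What is not proved.** The construction uses a flat interval of $r$, and we make no claim about generic payoffs. We do not identify the law of the random limit. We also leave open whether convergence can fail for smooth data when (3) is uniquely solvable for every horizon without exception.

## References

1. N. Al-Najjar, R. Smorodinsky, Pivotal players and the characterization of influence, *J. Econom. Theory* 92 (2000).
2. D. M. Ambrose, M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig Lopes, Pseudomeasure distributions for nonseparable, nonlocal mean field games, arXiv preprint, December 2025.
3. A. Bensoussan, J. Frehse, Smooth solutions of systems of quasilinear parabolic equations, *ESAIM Control Optim. Calc. Var.* 8 (2002), 169–193.
4. P. Cardaliaguet, F. Delarue, Selected topics in mean field games, *Proc. ICM 2022*.
5. P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, *The Master Equation and the Convergence Problem in Mean Field Games*, Ann. of Math. Studies 201, 2019.
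6. P. Cardaliaguet, C. Rainer, An example of multiple mean field limits in ergodic differential games, *NoDEA* 27 (2020).
7. A. Cecchin, P. Dai Pra, M. Fischer, G. Pelino, On the convergence problem in mean field games: a two state model without uniqueness, arXiv:1810.05492.
8. A. Cecchin, J. Dianetti, Convergence for linear quadratic potential mean field games, arXiv:2602.14842.
9. M. Cirant, J. Jackson, D. F. Redaelli, A non-asymptotic approach to stochastic differential games with many players under semi-monotonicity, arXiv preprint, 2025.
10. S. Daudin, J. Jackson, B. Seeger, A selection principle for submodular potential mean field games, arXiv:2612.15559.
11. F. Delarue, R. Foguen Tchuendom, Selection of equilibria in a linear quadratic mean-field game, arXiv:1808.09137.
12. J. Doncel, N. Gast, B. Gaujal, Discrete mean field games: existence of equilibria and convergence, *J. Dyn. Games* 6 (2019).
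13. P. J. Graber, A "trembling hand perfect" equilibrium for a certain class of mean field games, arXiv:2506.11868.
14. M. Kobylanski, Backward stochastic differential equations and partial differential equations with quadratic growth, *Ann. Probab.* 28 (2000).
15. D. Lacker, A general characterization of the mean field limit for stochastic differential games, arXiv:1408.2708.
16. D. Lacker, On the convergence of closed-loop Nash equilibria to the mean field game limit, arXiv:1808.02745.
17. D. Lacker, L. Le Flem, Closed-loop convergence for mean field games with common noise, arXiv:2107.03273.
18. C. Mou, J. Zhang, Wellposedness of second order master equations for mean field games with nonsmooth data, *Mem. Amer. Math. Soc.* (2024).
19. H. Xing, G. Žitković, A class of globally solvable Markovian quadratic BSDE systems and applications, arXiv:1603.00217.
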